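\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}

\title[Inverse mean curvature vector flow]{Existence of the inverse mean curvature vector flow in spacetimes without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a four-dimensional spacetime. The inverse mean curvature vector flow of surfaces in $(M,g)$ is a forward-backward parabolic system. We show that every small asymptotically flat perturbation of the Schwarzschild spacetime that satisfies the null energy condition contains a smooth solution that starts at an extremal sphere and becomes round at spatial infinity. We also construct eternal solutions near Minkowski space and long-time solutions in every asymptotically flat end. In arbitrary spacetimes, we prove local existence results and find an obstruction to starting the flow at an apparent horizon. In these settings, this answers the existence question raised by J.~Frauendiener and by H.~Bray, S.~Hayward, M.~Mars, and W.~Simon. Solutions were previously known only in spacetimes that have symmetries or are constructed together with the flow.
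\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a spacetime, that is, a smooth time-oriented Lorentzian manifold of dimension four. Our conventions are collected in Appendix \ref{app conventions} and Appendix \ref{app graphs}.

A smooth family $\{\Sigma_s\}$ of closed spacelike surfaces with spacelike mean curvature vector $\vec H$ is an \emph{inverse mean curvature vector flow} if its normal velocity is
\begin{equation}\label{flow}
-\frac{\vec H}{g(\vec H,\vec H)}.
\end{equation}
Inside a totally geodesic spacelike hypersurface, this is the inverse mean curvature flow that G.~Huisken and T.~Ilmanen \cite{HI} have used to prove the Riemannian Penrose inequality. In general, no hypersurface is given in advance and the flow generates its own. The interest in \eqref{flow} comes from its effect on the Hawking mass
$$
m_H(\Sigma)=\sqrt{\frac{|\Sigma|}{16\,\pi}}\,\bigg(1-\frac1{16\,\pi}\int_\Sigma g(\vec H,\vec H)\,\dd\mu\bigg).
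$$
In this paper, we construct solutions of \eqref{flow} in spacetimes that have no symmetry.

\subsection*{Outline of related results}
J.~Frauendiener has extended the monotonicity formula of R.~Geroch to spacetimes.

\begin{thm}[{\cite{Frauendiener}, \cite[Theorem 1]{BHMS}}]\label{monotone}
If $(M,g)$ satisfies the dominant energy condition, then $m_H$ is nondecreasing along every inverse mean curvature vector flow of spheres.
\end{thm}

A flow that connects a horizon to large round spheres at spatial infinity therefore yields the Penrose inequality. Existence and regularity are singled out as the main open question in \cite{Frauendiener}. It is also asked there whether the flow reaches spatial infinity and how its singular start at the horizon should be understood.

The difficulty, observed by G.~Huisken and T.~Ilmanen, is that \eqref{flow} is forward parabolic in the direction of $\vec H$ and backward parabolic in the timelike normal direction orthogonal to $\vec H$. One cannot expect a solution to start from a given surface. H.~Bray, S.~Hayward, M.~Mars, and W.~Simon \cite[\S1]{BHMS} list local existence, global existence, and the limits at the horizon and at infinity as the steps that remain. They propose a weak formulation and note that not even local existence results are available; see also \cite{BC}, \cite[\S7.3]{Mars}, and \cite[\S1]{BJ}.

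There are solutions in spherically symmetric and in static spacetimes. The closest earlier work is that of H.~Xu \cite{Xu}, who has constructed infinitely many further spacetimes with smooth global solutions. There, the metric is chosen so that a given family of surfaces solves \eqref{flow}, and the case of general perturbations of Minkowski space is left as a problem. Existence theories have been developed for other equations that are posed inside a fixed initial data set; see, e.g., the work of G.~Huisken and M.~Wolff \cite{HW}, S.~Hirsch \cite{Hirsch}, and C.~Dong \cite{Dong}.

\subsection*{Outline of the results}
Fix $\theta,\,\tau\in(0,1)$. We denote by $(M_0,\bar g)$ and $(M_{1/2},\bar g)$ neighborhoods of the slice $\{t=0\}$ in Minkowski space and of the closed exterior slice $\{t=0\}$ in the Schwarzschild spacetime of mass $1/2$. They open like the cone $\{|t|<\theta\,r\}$. The norm $\|\cdot\|_{(k)}$ controls $k$ derivatives and decay of rate $\tau$. Other positive masses are covered by scaling.

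First, we obtain global solutions near Minkowski space and, as a consequence, near spatial infinity.

\begin{thm}\label{thm Minkowski}
There is $\eps>0$ with the following property. If $g$ is a smooth metric on $M_0$ with $\|g-\bar g\|_{(10)}\leq\eps$, then there is an inverse mean curvature vector flow $\{\Sigma_s:s\in\R\}$ in $(M_0,g)$. The spheres $\Sigma_s$ foliate a spacelike hypersurface, shrink to the origin as $s\to-\infty$, and are asymptotically round \eqref{round} as $s\to\infty$.
\end{thm}

\begin{coro}\label{coro AF}
Every asymptotically flat end of rate $\tau$ of a spacetime contains an asymptotically round inverse mean curvature vector flow $\{\Sigma_s:s>0\}$.
\end{coro}

Second, we connect the horizon to infinity. This is our main result. A spacelike surface is called \emph{extremal} if $\vec H=0$. Every metric close to the Schwarzschild metric has a unique extremal sphere $\Sigma_0$ that is $C^{2,1/2}$-close to the bifurcation sphere; see Section \ref{sec horizon}.

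\begin{thm}\label{thm Schwarzschild}
There is $\eps>0$ with the following property. If $g$ is a smooth metric on $M_{1/2}$ with $\|g-\bar g\|_{(10)}\leq\eps$ that satisfies the null energy condition, then there is an inverse mean curvature vector flow $\{\Sigma_s:s>0\}$ in $(M_{1/2},g)$. The spheres $\Sigma_s$ foliate a spacelike hypersurface, converge to $\Sigma_0$ in $C^2$ as $s\searrow0$, and are asymptotically round as $s\to\infty$.
\end{thm}

\begin{rema}\text{ }
\begin{enumerate}[(i)]
\item Assume that $\tau>1/2$ and that $\{t=0\}$ has integrable scalar curvature. In each of these results, $m_H(\Sigma_s)$ then converges to the ADM energy $E$; see Lemma \ref{lem mass}. Under the dominant energy condition, the Hawking mass in Theorem \ref{thm Schwarzschild} passes monotonically from $\sqrt{|\Sigma_0|/16\,\pi}$ to $E$, as proposed in \cite{Frauendiener}. We do not claim the resulting inequality as new. A proof of the spacetime Penrose inequality has been announced in \cite{OpenAI}.
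\item The null energy condition is used only along $\Sigma_0$. Its role is visible in spherical symmetry, where the flow follows the gradient of the area radius. If $\eps\,(u^2-v^2)$ is added to the area radius near the bifurcation sphere, then the gradient lines spiral and no spherically symmetric flow starts at $\Sigma_0$. Here, $u$ and $v$ are the Kruskal coordinates.
\item Theorem \ref{thm Minkowski} and Theorem \ref{thm Schwarzschild} are perturbative. For large data, singularities occur already in the time-symmetric case. We do not address weak solutions or uniqueness.
\end{enumerate}
\end{rema}

Third, we prove local results that require no smallness. The first shows that the surfaces through which a flow passes are dense.

\begin{thm}\label{thm local}
Let $\Sigma$ be a closed spacelike surface with spacelike mean curvature vector in a spacetime. Every $C^2$-neighborhood of $\Sigma$ contains an inverse mean curvature vector flow $\{\Sigma_s:s\in(0,\delta)\}$ for some $\delta>0$.
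\end{thm}

The second explains why the flow in Theorem \ref{thm Schwarzschild} starts at an extremal surface and not at a general apparent horizon. Given a null normal $\ell$ of a surface with second fundamental form $A$, let
\begin{equation}\label{F}
F(\ell)=|g(A,\ell)|^2+\operatorname{Ric}(\ell,\ell).
\end{equation}

\begin{thm}\label{thm start}
Let $\Sigma_0$ be a closed connected spacelike surface in a spacetime that satisfies the null energy condition.
\begin{enumerate}[(i)]
\item Suppose that, at some point of $\Sigma_0$, $\vec H$ is null and $F(\vec H)>0$. Then no inverse mean curvature vector flow $\{\Sigma_s:s\in(0,\delta)\}$ converges to $\Sigma_0$ in $C^4$ as $s\searrow0$.
\item Suppose that $\Sigma_0$ is extremal and strictly stable, and that $F$ does not vanish identically for either of the two null normal directions. Then there is an inverse mean curvature vector flow $\{\Sigma_s:s\in(0,\delta)\}$ that converges to $\Sigma_0$ in $C^2$ as $s\searrow0$.
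\end{enumerate}
\end{thm}

\subsection*{Outline of our arguments}
In a suitable parameter $\sigma\in\R$, the linearization of \eqref{flow} at the centered spheres splits into a heat equation for the radius and a backward heat equation for the time coordinate. We integrate the former from $-\infty$ and the nonconstant modes of the latter from $+\infty$. This is the Lyapunov-Perron method, which is also used for other ill-posed evolution equations; see, e.g., \cite{PSS}. It leads to Theorem \ref{thm Minkowski} once the boosts are accounted for.

The main difficulty in Theorem \ref{thm Schwarzschild} is the mean $\beta(\sigma)$ of the time coordinate. Near the bifurcation sphere, time translations are boosts of the normal plane. A general perturbation breaks this symmetry at leading order. As a result, $\beta$ drifts for an infinite parameter time as $\sigma\to-\infty$, and the perturbation is amplified by the factor $e^{|\beta|}$.

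We truncate the dependence on $\beta$, solve the truncated problem, and then show that the truncation is not active. To this end, we freeze $\beta$, perform a Lyapunov-Schmidt reduction on the sphere, and compute the reduced function by integration by parts; see \cite{EK} for this technique in the setting of constant mean curvature spheres. We find that, up to controlled errors,
$$
\beta'=c_+\,e^{\beta}-c_-\,e^{-\beta}.
$$
Here, $c_\pm$ are positive multiples of the integrals of \eqref{F} over $\Sigma_0$ for the two null normals. The null energy condition gives $c_\pm\geq0$, so the drift is restoring as $\sigma\to-\infty$. The equilibrium may be arbitrarily far from $0$, however small $\eps$ is. An interpolation inequality, which uses the sign of \eqref{F} again, shows that the amplified perturbation remains small all the way to the equilibrium.

\section{The flow near the centered spheres}\label{sec setup}

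Let $m\in\{0,1/2\}$. In this section, we assume that $g$ is a smooth metric on $M_m$ with $\|g-\bar g\|_{(8)}=O(\eps)$, where $\eps>0$ is small. If $m=0$, we also assume that $g=\bar g$ at the origin. Constants are independent of $g$ and $\eps$. We write $G=O_2(K)$ if $G$ and its derivatives up to order two in all variables are $O(K)$.

Given $\sigma\in\R$, let
$$
\lambda=2\,m+e^{2\sigma},\qquad \kappa=1-\frac{2\,m}\lambda,\qquad s=2\log\lambda,\qquad
\psi=\begin{cases}e^{-2\tau|\sigma|}&\text{if }m=0,\\ \lambda^{-\tau}&\text{if }m=1/2.\end{cases}
$$
Note that $\lambda'=2\,\kappa\,\lambda$, $\kappa'=2\,\kappa\,(1-\kappa)$, $s'=4\,\kappa$, and
\begin{equation}\label{psi}
\psi(\varsigma)\leq e^{2\tau|\varsigma-\sigma|}\,\psi(\sigma)\qquad\text{for all }\sigma,\,\varsigma\in\R.
\end{equation}
For fixed $\sigma,\,\beta\in\R$, we introduce coordinates $(a,b,\omega)$, where $\omega\in S^2$, by
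\begin{equation}\label{chart}
r=2\,m+e^{2\sigma+a}\qquad\text{and}\qquad t=\beta+\lambda\,b.
\end{equation}
Let $\Sigma(\sigma,\beta,w)$ be the graph of $w=(a,b):S^2\to\R^2$ in this chart. Let $\cW(\sigma,\beta,j^2w)=4\,\kappa\,\cV$, where $\cV$ is the velocity \eqref{graph flow} of this graph. We define
\begin{align*}
\cL w&=\big(\partial_\sigma a-\Delta a+2\,(1-\kappa)\,a,\ \partial_\sigma b+\Delta b+2\,\kappa\,b\big),\\
\cE(\sigma,\beta,j^2w)&=\big(\cW^1-2-\Delta a+2\,(1-\kappa)\,a,\ \cW^2+\Delta b\big),
\end{align*}
where $\Delta$ is the Laplace operator of the unit sphere. In the chart \eqref{chart}, the velocity of a family $\Sigma(\sigma,\beta(\sigma),w(\sigma,\cdot))$ with respect to $\sigma$ is $(2+\partial_\sigma a,\ \partial_\sigma b+2\,\kappa\,b+\lambda^{-1}\beta')$. This family solves \eqref{flow} with parameter $s$ if and only if
\begin{equation}\label{system}
\cL w+(0,\lambda^{-1}\,\beta')=\cE(\sigma,\beta,j^2w).
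\end{equation}

\begin{lem}\label{lem model}
There is $\delta_0>0$ such that, for $|j^2w|\leq\delta_0$, $\bar\cE$ depends only on $\kappa$ and $j^2w$ and is smooth for $\kappa\in[0,1]$. Moreover,
$$
\bar\cE=\big(2\,(1-\kappa)\,(e^{-a}-1+a),\,0\big)+\mathcal B(\kappa,j^2w)\cdot(\nabla w,\nabla^2w),
$$
where $\mathcal B$ is smooth and vanishes at $j^2w=0$.
\end{lem}

\begin{proof}
The vector \eqref{flow} does not change if the metric is scaled. With $\varrho=1+\kappa\,(e^a-1)$, we have
\begin{equation}\label{scaled}
\lambda^{-2}\,\bar g=\kappa\,e^a\,(\varrho\,\dd a^2-\varrho^{-1}\,\dd b^2)+\varrho^2\,g_{S^2}.
\end{equation}
The area density of the graph of $w$ is smooth in $\kappa\in[0,1]$ and equals
$$
\varrho^2+\frac\kappa2\,e^a\,(\varrho\,|\nabla a|^2-\varrho^{-1}\,|\nabla b|^2)+O(\kappa^2\,|\nabla w|^4).
$$
It is constant if $\kappa=0$. By \eqref{EL}, $\kappa^{-1}E_i$ and $\kappa\,\eta^{ij}$ are therefore smooth for $\kappa\in[0,1]$. We compute modulo smooth terms that vanish where $(\nabla w,\nabla^2w)=0$ and vanish to second order at $j^2w=0$. This gives
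$$
\kappa^{-1}E_1\equiv2\,e^a\,\varrho^{-1}-\Delta a,\qquad \kappa^{-1}E_2\equiv\Delta b,\qquad (\kappa\,\eta^{ij})\equiv e^{-a}\operatorname{diag}(\varrho^{-1},-\varrho).
$$
In particular, $\kappa^{-1}\eta^{ij}E_iE_j$ is close to $4$, so that $\vec H$ is spacelike and $\bar\cW$ is smooth. We obtain
$$
\bar\cW\equiv(2\,\varrho\,e^{-a}+\Delta a,\,-\Delta b).
$$
Since $\varrho\,e^{-a}=\kappa+(1-\kappa)\,e^{-a}$, the assertion follows.
\end{proof}

\begin{lem}\label{lem outer}
Let $\sigma_1\leq0$. Assume that $m=0$ or that $\sigma\geq\sigma_1$. After decreasing $\delta_0$ independently of $\sigma_1$, we have
$$
\cE-\bar\cE=O_2(\eps\,\psi)
$$
as a function of $(\sigma,\lambda^{-1}\beta,j^2w)$ where $\lambda^{-1}|\beta|\leq\delta_0$ and $|j^2w|\leq\delta_0$. The constant may depend on $\sigma_1$.
\end{lem}

\begin{proof}
We choose $\delta_0$ so that the points in question lie in $M_m$. Consider the components of $\lambda^{-2}(g-\bar g)$ in the chart \eqref{chart} as functions of $(\sigma,\lambda^{-1}\beta,a,b,\omega)$. Together with four derivatives, they are $O(\eps\,\psi)$ if $\sigma\geq\sigma_1$. If $m=0$ and $\sigma\leq0$, they are $O(\eps\,\lambda)$ because $g=\bar g$ at the origin. In either case, $\kappa$ is bounded away from $0$, so that the metrics \eqref{scaled} are uniformly nondegenerate. Since $\cV$ depends smoothly on the $1$-jet of the metric, the assertion follows.
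\end{proof}

Let $\|\cdot\|_{0,\sigma}$ and $\|\cdot\|_{2,\sigma}$ be the parabolic H\"older norms $C^{1/2,1/4}$ and $C^{5/2,5/4}$ on $[\sigma-1,\sigma+1]\times S^2$. We write $\langle f\rangle$ for the mean of $f$ over $S^2$ and $f^\perp=f-\langle f\rangle$. Let $\hat\sigma=-\infty$ if $m=0$ and $\hat\sigma=0$ if $m=1/2$.

Given $\delta>0$, let $\cK_\delta$ be the set of pairs $(w,\beta)$, where $w=(a,b):\R\times S^2\to\R^2$ and $\beta:\R\to\R$ is locally Lipschitz, such that $\langle b\rangle=0$, $\beta(\hat\sigma)=0$, and
$$
\|w\|_{2,\sigma}\leq\delta\ \text{ and }\ |\beta'|\leq\delta\,\lambda\,\psi\ \text{ for all }\sigma,\qquad \|w^\perp\|_{2,\sigma}\leq\delta\,\psi\ \text{ for all }\sigma\geq0.
$$
This set is convex and compact with respect to locally uniform convergence. Let $(w,\beta)\in\cK_\delta$. Integration gives
\begin{equation}\label{beta bound}
|\beta|\leq C\,\delta\,\lambda\,\psi\ \text{ if }m=0\text{ or }\sigma\geq0,\qquad |\beta|\leq2\,\delta\,|\sigma|\ \text{ if }m=1/2\text{ and }\sigma\leq0.
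\end{equation}
If $\delta$ is small, Lemma \ref{lem model} and the inequality $1-\kappa\leq\psi$ show that
\begin{equation}\label{quadratic}
\|\bar\cE(\kappa,j^2w)\|_{0,\sigma}\leq C\,\delta^2\,\psi\qquad\text{if }m=1/2\text{ or }\sigma\geq-2.
\end{equation}

\begin{lem}\label{lem linear}
Let $f=(f^1,f^2)$ satisfy $\|f\|_{0,\sigma}\leq\psi$ for all $\sigma$. Define $w=(a,b)$ and $\beta$ by
\begin{equation}\label{Duhamel}
\begin{aligned}
a(\sigma)&=\int_{-\infty}^\sigma\frac{\kappa(\varsigma)}{\kappa(\sigma)}\,e^{(\sigma-\varsigma)\Delta}f^1(\varsigma)\,\dd\varsigma,\\
b(\sigma)&=-\int_\sigma^\infty\frac{\lambda(\varsigma)}{\lambda(\sigma)}\,e^{(\varsigma-\sigma)\Delta}f^2(\varsigma)^\perp\,\dd\varsigma,\qquad
\beta(\sigma)=\int_{\hat\sigma}^\sigma\lambda\,\langle f^2\rangle\,\dd\varsigma.
\end{aligned}
\end{equation}
Then $\cL w+(0,\lambda^{-1}\beta')=f$ and $(w,\beta)\in\cK_C$. If $m=0$, let $\Pi_1$ be the projection onto the first spherical harmonics and define $\xi\in\R^3$ by
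$$
\xi\cdot\omega=-\int_{-\infty}^\infty\Pi_1f^2(\varsigma)\,\dd\varsigma.
$$
Then $|\xi|\leq C$ and $\|w-(0,\xi\cdot\omega)\|_{2,\sigma}\leq C\,\psi$ for all $\sigma\leq0$.
\end{lem}

\begin{proof}
The equation follows from Duhamel's principle. By the interior Schauder estimates for the forward and the backward heat equation, it suffices to bound the $C^0$-norms. The norm of $e^{t\Delta}$ on $C^0(S^2)$ is $1$. It is $O(e^{-2t})$ on functions with mean zero and $O(e^{-6t})$ on those that also lie in the kernel of $\Pi_1$.

If $m=0$, then $\kappa=1$ and $\psi$ is integrable. If $m=1/2$, then $\kappa$ is comparable to $\min\{1,e^{2\sigma}\}$. In either case, $|a|\leq C$. Since $\kappa$ is nondecreasing and $\tau<1$, \eqref{psi} gives $|a^\perp|\leq C\,\psi$. If $m=1/2$ or $\sigma\geq0$, then
$$
|b(\sigma)|\leq C\,\psi(\sigma)\int_\sigma^\infty e^{-2(\varsigma-\sigma)}\,\bigg(\frac{\lambda(\varsigma)}{\lambda(\sigma)}\bigg)^{1-\tau}\dd\varsigma\leq C\,\psi(\sigma)\int_\sigma^\infty e^{-2\tau(\varsigma-\sigma)}\,\dd\varsigma\leq C\,\psi(\sigma).
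$$
Finally, let $m=0$ and $\sigma\leq0$. Then
$$
|a|+|\Pi_1b-\xi\cdot\omega|\leq C\int_{-\infty}^\sigma\psi\,\dd\varsigma\leq C\,\psi(\sigma)\qquad\text{and}\qquad |b-\Pi_1b|\leq C\int_\sigma^\infty e^{-4(\varsigma-\sigma)}\,\psi\,\dd\varsigma\leq C\,\psi(\sigma).\qedhere
$$
\end{proof}

\begin{lem}\label{lem flow}
Let $\delta>0$ be small and let $(w,\beta)\in\cK_\delta$ solve \eqref{system}, with $\vec H$ spacelike. The corresponding spheres form a smooth inverse mean curvature vector flow, foliate a spacelike hypersurface, and are asymptotically round.
\end{lem}

\begin{proof}
Averaging \eqref{system} gives $\beta'=\lambda\,\langle\cE^2\rangle\in C^{1/4}_{loc}$. By Lemma \ref{lem regularity}, the flow is smooth. Since $2+\partial_\sigma a>0$, $r$ has positive derivative with respect to $\sigma$ for every $\omega$. Hence, the spheres foliate a hypersurface. It is spacelike because \eqref{flow} is. As $\sigma\to\infty$, the mean of $r$ is comparable to $\lambda$, while $r^\perp$ and $t=\beta+\lambda\,b$ are $O(\lambda^{1-\tau})$ in $C^2(S^2)$. The area radius is therefore $\langle r\rangle+O(\lambda^{1-\tau})$, and \eqref{round} follows.
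\end{proof}

\section{Proof of Theorem \ref{thm Minkowski}}

\begin{proof}[Proof of Theorem \ref{thm Minkowski}]
We pull back $g$ by a compactly supported diffeomorphism that is linear near the origin and $O(\eps)$-close to the identity. In this way, we arrange that $g=\bar g$ at the origin.

Let $\xi\in\R^3$ be small. The centered round spheres in the hyperplane $\{t=\xi\cdot x\}$ solve \eqref{flow} for $\bar g$. They correspond to $\beta=0$ and
$$
w_\xi=\bigg(-\frac12\log(1-(\xi\cdot\omega)^2),\ \frac{\xi\cdot\omega}{\sqrt{1-(\xi\cdot\omega)^2}}\bigg).
$$
Let $q_\xi=w_\xi-(0,\xi\cdot\omega)$. Then $q_\xi=O(|\xi|^2)$ with all derivatives, and its second component has mean zero. Since $\cL(0,\xi\cdot\omega)=0$,
\begin{equation}\label{boost}
\cL q_\xi=\bar\cE(1,j^2w_\xi).
\end{equation}
Fix $\chi\in C^\infty(\R)$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$.

Let $\mathcal C$ be the set of triples $(\tilde w,\beta,\xi)$ with $(\tilde w,\beta)\in\cK_\delta$, $|\xi|\leq\delta$, and $\|\tilde w-(0,\xi\cdot\omega)\|_{2,\sigma}\leq\delta\,\psi$ for all $\sigma\leq0$. This set is convex and compact. Given such a triple, let
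$$
w=\tilde w+\chi\,q_\xi\qquad\text{and}\qquad f=\cE(\sigma,\beta,j^2w)-\cL(\chi\,q_\xi).
$$
We claim that
\begin{equation}\label{f Minkowski}
\|f\|_{0,\sigma}\leq C\,(\eps+\delta^2)\,\psi.
\end{equation}
By \eqref{beta bound}, $\lambda^{-1}\beta$ and its derivative are $O(\delta)$. By Lemma \ref{lem outer}, we may thus replace $\cE$ by $\bar\cE$. For $\sigma\geq-2$, the claim now follows from \eqref{quadratic}. For $\sigma\leq-2$, we use \eqref{boost}, the identity $w-w_\xi=\tilde w-(0,\xi\cdot\omega)$, and that $\bar\cE$ vanishes to second order at $0$:
$$
\|\bar\cE(1,j^2w)-\bar\cE(1,j^2w_\xi)\|_{0,\sigma}\leq C\,\delta\,\|w-w_\xi\|_{2,\sigma}\leq C\,\delta^2\,\psi.
$$

Lemma \ref{lem linear} assigns a new triple to $f$. If $\delta$ is a large fixed multiple of $\eps$ and $\eps$ is small, this defines a map $\mathcal C\to\mathcal C$. Along a convergent sequence in $\mathcal C$, the jets $j^2\tilde w$ converge locally uniformly, and so do the functions $f$. By \eqref{f Minkowski} and dominated convergence in \eqref{Duhamel}, the map is continuous. The Schauder-Tychonoff theorem provides a fixed point.

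For this fixed point, $(w,\beta)\in\cK_{2\delta}$ solves \eqref{system}. As $\sigma\to-\infty$, we have $r+|t|=O(\lambda)\to0$. The remaining assertions follow from Lemma \ref{lem flow}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro AF}]
Let $g_\rho$ be the pull-back of $\rho^{-2}g$ by the dilation with factor $\rho$. Let $\zeta$ be smooth with $\zeta(r)=0$ for $r\leq1$ and $\zeta(r)=1$ for $r\geq2$. For large $\rho$, the metric $\bar g+\zeta\,(g_\rho-\bar g)$ is defined on $M_0$, with $\theta/2$ in place of $\theta$, and its distance to $\bar g$ is $O(\rho^{-\tau})$. We apply Theorem \ref{thm Minkowski}. For large $s$, the spheres lie in $\{r>2\}$. We scale back and shift $s$.
\end{proof}

\section{The flow near the extremal sphere}\label{sec horizon}

In this section, we assume that $m=1/2$ and that $g$ is as in Theorem \ref{thm Schwarzschild}.

We consider graphs $Z=(U,V)$ over $S^2$ in the Kruskal chart $z=(u,v)$. For $\bar g$, the area density is $1+\frac2e\,(U\,V+\nabla U\cdot\nabla V)$ up to terms of fourth order. The Jacobi operator of the bifurcation sphere is therefore $\bar J=1-\Delta$. By the implicit function theorem and elliptic regularity, $g$ has a unique small extremal graph $Z_0$. It is smooth with $\|Z_0\|_{C^{10}}=O(\eps)$.

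We pull back $g$ by a diffeomorphism
$$
(z,\omega)\mapsto\big(z+\zeta(z)\,(Z_0(\omega)+G(\omega)\,z),\,\omega\big),
$$
where $\zeta$ is a fixed cutoff function and $G$ is a matrix with $\|G\|_{C^9}=O(\eps)$. For a suitable choice of $G$, we obtain that $\Sigma_0=\{z=0\}$, that $\|g-\bar g\|_{(8)}=O(\eps)$, and that the normal metric $\eta$ of $\Sigma_0$ is $\eta_0=\frac4e\,\dd u\,\dd v$.

The Jacobi operator $J$ of $\Sigma_0$ now has the form \eqref{Jacobi} with $k=2/e$. We have $\|F_\pm\|_{C^6}=O(\eps)$ and, by the null energy condition, $F_\pm\geq0$. Let
$$
c_\pm=\frac{e}{2\,|\Sigma_0|}\int_{\Sigma_0}F_\pm\,\dd\mu\qquad\text{and}\qquad \phi(\beta)=c_+\,e^\beta+c_-\,e^{-\beta}.
$$
We define $\beta_\pm=\infty$ if $c_\pm=0$ and
\begin{equation}\label{beta pm}
\beta_\pm=\frac12\log\frac1\eps+\frac12\log\max\Big\{1,\frac{c_\mp}{c_\pm}\Big\}
\end{equation}
otherwise. Let $I=\{\beta\in\R:-\beta_-\leq\beta\leq\beta_+\}$.

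\begin{lem}\label{lem interpolation}
For all $\beta\in I$, there holds $e^{\pm\beta}\,\|F_\pm\|_{C^2}\leq C\sqrt\eps$.
\end{lem}

\begin{proof}
By the Gagliardo-Nirenberg inequality on $S^2$ and since $F_\pm\geq0$,
$$
\|F_\pm\|_{C^2}\leq C\,\|F_\pm\|_{L^1}^{1/2}\,\|F_\pm\|_{C^6}^{1/2}\leq C\sqrt{c_\pm\,\eps}.
$$
This proves the assertion if $c_\pm=0$. Otherwise, $e^{\pm\beta}\sqrt{c_\pm\,\eps}\leq\max\{\sqrt{c_+},\sqrt{c_-}\}\leq C\sqrt\eps$.
\end{proof}

Let $J_\beta$ be the operator \eqref{Jacobi} with $F_\pm$ replaced by $e^{\pm\beta}F_\pm$. Let
$$
\hat Z_\infty(w)=(\hat U,\hat V)=\big(e^{(1+a+b)/2},\,e^{(1+a-b)/2}\big).
$$
For $\beta\in I$, we define
\begin{equation}\label{W infinity}
\begin{aligned}
\cW_\infty(\beta,j^2w)&=4\,(D_w\hat Z_\infty)^{-1}\,\frac{J_\beta\hat Z_\infty}{\eta_0(J_\beta\hat Z_\infty,J_\beta\hat Z_\infty)},\\
\cE_\infty(\beta,j^2w)&=(\cW^1_\infty-2-\Delta a+2\,a,\ \cW_\infty^2+\Delta b),\\
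\cL_\infty w&=(\partial_\sigma a-\Delta a+2\,a,\ \partial_\sigma b+\Delta b).
\end{aligned}
\end{equation}

\begin{lem}\label{lem inner}
After decreasing $\delta_0$, there is $\sigma_0<0$ independent of $g$ and $\eps$ such that the following holds. On the set where $\sigma\leq\sigma_0$, $\beta\in I$, $|\beta|\leq|\sigma|/3$, and $|j^2w|\leq\delta_0$, the vector $\vec H$ is spacelike and
$$
\cE-\bar\cE=O_2(\sqrt\eps),\qquad \cE-\cE_\infty=O_2(e^{\sigma/2}).
$$
Moreover, $\cE_\infty-\bar\cE(0,\cdot)=O_2(\sqrt\eps)$ where $\beta\in I$ and $|j^2w|\leq\delta_0$.
\end{lem}

\begin{proof}
In the Kruskal chart, $\Sigma(\sigma,\beta,w)$ is the graph of $Z=B\,\hat Z$, where
\begin{equation}\label{Kruskal graph}
B=\operatorname{diag}(e^{\sigma+\beta/2},e^{\sigma-\beta/2}),\qquad \hat Z=\big(e^{(r+a+\lambda b)/2},\,e^{(r+a-\lambda b)/2}\big),\qquad r=1+e^{2\sigma+a}.
\end{equation}
Note that $|B|\leq e^{5\sigma/6}$. The map $\hat Z$ is smooth in $(e^{2\sigma},w)$ and equals $\hat Z_\infty$ at $e^{2\sigma}=0$. With $h$ and $\eta$ as in Appendix \ref{app graphs}, let $\hat h=B^{-1}h$ and $\hat\eta=e^{-2\sigma}B\,\eta\,B$. Since $\kappa=\lambda^{-1}e^{2\sigma}$,
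\begin{equation}\label{W inner}
\cW=4\,\lambda^{-1}\,(D_w\hat Z)^{-1}\,\frac{\hat h}{\hat\eta(\hat h,\hat h)}.
\end{equation}
As functions of $j^2Z$, $h-JZ$ vanishes to second order and $\eta-\eta_0$ to first order at $0$. Moreover,
$$
B^{-1}J\,B=J_\beta,\qquad e^{-2\sigma}B\,\eta_0\,B=\eta_0,\qquad |B^{-1}|\,|B|^2=e^{-2\sigma}|B|^3=e^{\sigma+3|\beta|/2}\leq e^{\sigma/2}.
$$
Differentiation with respect to $\sigma$ or $\beta$ only multiplies the entries of $B$ by constants. Taylor's theorem now gives
$$
\hat h=J_\beta\hat Z+O_2(e^{\sigma/2})\qquad\text{and}\qquad\hat\eta=\eta_0+O_2(e^{\sigma/2}).
$$
The same expansions hold for $\bar g$ with $\bar J$ in place of $J_\beta$. The remainders for $g$ and for $\bar g$ differ by $O_2(\eps\,e^{\sigma/2})$. By Lemma \ref{lem interpolation}, the coefficients of $J_\beta-\bar J$ are $O_2(\sqrt\eps)$. Finally, $\eta_0(\bar J\hat Z_\infty,\bar J\hat Z_\infty)=4$ at $j^2w=0$. Thus, the denominators in \eqref{W infinity} and \eqref{W inner} exceed $1$ if $\delta_0$, $e^{\sigma_0}$, and $\eps$ are small. The assertions follow from these two formulas.
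\end{proof}

We now solve the limiting equation modulo the constant mode of its second component and compute the obstruction.

\begin{prop}\label{prop LS}
For every $\beta\in I$, there are $w_\beta=(a,b)\in C^{2,1/2}(S^2,\R^2)$ with $\langle b\rangle=0$ and $\Phi(\beta)\in\R$, both of size $O(\sqrt\eps)$, such that
\begin{equation}\label{stationary}
\cL_\infty w_\beta+(0,\Phi(\beta))=\cE_\infty(\beta,j^2w_\beta).
\end{equation}
There holds
\begin{equation}\label{Phi}
\Phi(\beta)=c_+\,e^\beta-c_-\,e^{-\beta}+O(\sqrt\eps\,\phi(\beta)).
\end{equation}
\end{prop}

\begin{proof}
The map $(a,b,\Phi)\mapsto(2\,a-\Delta a,\,\Delta b+\Phi)$, where $\langle b\rangle=0$, is an isomorphism onto $C^{0,1/2}(S^2,\R^2)$. Existence follows from Lemma \ref{lem model}, Lemma \ref{lem inner}, and the contraction principle.

Equation \eqref{stationary} states that $\cW_\infty=(2,\Phi)$. Let
$$
Y=D_w\hat Z_\infty\,(2,\Phi)=\big((1+\Phi/2)\,\hat U,\,(1-\Phi/2)\,\hat V\big).
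$$
The map $X\mapsto4\,X/\eta_0(X,X)$ is an involution. By \eqref{W infinity}, $J_\beta\hat Z_\infty=4\,Y/\eta_0(Y,Y)$. We pair this identity with the infinitesimal boost $(\hat U,-\hat V)$ and obtain that
$$
\eta_0\big(J_\beta\hat Z_\infty,(\hat U,-\hat V)\big)=-\frac{2\,\Phi}{1-\Phi^2/4}.
$$
By \eqref{Jacobi}, the left-hand side equals
$$
k\,(\hat U\,L^*\hat V-\hat V\,L\hat U)-e^\beta F_+\,\hat U^2+e^{-\beta}F_-\,\hat V^2.
$$
The first term integrates to zero. Consequently,
$$
\frac{2\,|\Sigma_0|\,\Phi}{1-\Phi^2/4}=\int_{\Sigma_0}e^\beta F_+\,\hat U^2-e^{-\beta}F_-\,\hat V^2\,\dd\mu.
$$
Since $F_\pm\geq0$ and since $\hat U^2$ and $\hat V^2$ are $e+O(\sqrt\eps)$, this gives \eqref{Phi}.
\end{proof}

\section{Proof of Theorem \ref{thm Schwarzschild}}

We keep the assumptions of Section \ref{sec horizon}. Given $(w,\beta)\in\cK_\delta$, let $\tilde\beta(\sigma)$ be the point of $I$ closest to $\beta(\sigma)$ if $\sigma\leq0$, and let $\tilde\beta(\sigma)=\beta(\sigma)$ if $\sigma\geq0$. Note that $|\tilde\beta|\leq|\beta|$ and $|\tilde\beta'|\leq|\beta'|$. By \eqref{beta bound}, $\tilde\beta=\beta$ on $[\sigma_0-2,\infty)$ if $\delta$ and $\eps$ are small.

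\begin{lem}\label{lem truncated}
There are $\delta=O(\sqrt\eps)$ and $(w,\beta)\in\cK_\delta$ such that
\begin{equation}\label{truncated}
\cL w+(0,\lambda^{-1}\beta')=\cE(\sigma,\tilde\beta,j^2w).
\end{equation}
\end{lem}

\begin{proof}
Given $(w,\beta)\in\cK_\delta$, let $f=\cE(\sigma,\tilde\beta,j^2w)$. In view of \eqref{beta bound}, Lemma \ref{lem inner} applies for $\sigma\leq\sigma_0$ and Lemma \ref{lem outer} applies for $\sigma\geq\sigma_0-2$. Together with \eqref{quadratic}, we obtain
$$
\|f\|_{0,\sigma}\leq C\,(\sqrt\eps+\delta^2)\,\psi.
$$
If $\delta$ is a large fixed multiple of $\sqrt\eps$, then Lemma \ref{lem linear} defines a map $\cK_\delta\to\cK_\delta$. As in the proof of Theorem \ref{thm Minkowski}, this map is continuous and has a fixed point.
\end{proof}

In the next lemma, it is essential that every error term is either small compared to $\phi$ or integrable.

\begin{lem}\label{lem drift}
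Let $(w,\beta)$ be as in Lemma \ref{lem truncated}. For all $\sigma\leq\sigma_0$,
$$
\beta'=c_+\,e^{\tilde\beta}-c_-\,e^{-\tilde\beta}+O(\sqrt\eps\,\phi(\tilde\beta))+O(e^{\sigma/2}).
$$
\end{lem}

\begin{proof}
For $\sigma\leq\sigma_0$, let
$$
N(\sigma)=\sup_{\varsigma\leq\sigma_0}e^{-|\varsigma-\sigma|/2}\,|\beta'(\varsigma)|\qquad\text{and}\qquad P(\sigma)=\phi(\tilde\beta(\sigma))+e^{\sigma/2}.
$$
Since $|\beta'|\leq2\,\delta\leq1/2$ in this range, $N$ is finite and
\begin{equation}\label{slow}
N(\varsigma)\leq e^{|\varsigma-\sigma|/2}N(\sigma),\qquad P(\varsigma)\leq e^{|\varsigma-\sigma|/2}P(\sigma).
\end{equation}
By Lemma \ref{lem inner}, equation \eqref{truncated} takes the form
\begin{equation}\label{limit equation}
\cL_\infty w+(0,\lambda^{-1}\beta')=\cE_\infty(\tilde\beta,j^2w)+\mathcal R
\end{equation}
on $(-\infty,\sigma_0]\times S^2$, where the local $C^{1/2,1/4}$-norms of $\mathcal R$ are $O(e^{\sigma/2})$.

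Fix $\sigma\leq\sigma_0$. Let $\beta_*=\tilde\beta(\sigma)$ and $d=w-w_{\beta_*}$. The second component of $d$ has mean zero, and so does that of $\cL_\infty d$. We subtract \eqref{stationary} from \eqref{limit equation} and remove the mean of the second component. Recall that $\cE_\infty$ is the sum of a function of $j^2w$ that vanishes to second order at $0$ and a term $O_2(\sqrt\eps)$. Since $w$ and $w_{\beta_*}$ are $O(\sqrt\eps)$, we find that
\begin{equation}\label{Ld}
\|\cL_\infty d\|_{0,\varsigma}\leq C\sqrt\eps\,\big(\|d\|_{2,\varsigma}+\|\tilde\beta-\beta_*\|_{0,\varsigma}\big)+C\,e^{\varsigma/2}\qquad\text{for }\varsigma\leq\sigma_0-1.
\end{equation}
In this range, we also have
\begin{equation}\label{beta difference}
\|\tilde\beta-\beta_*\|_{0,\varsigma}\leq C\,(1+|\varsigma-\sigma|)\,e^{|\varsigma-\sigma|/2}\,N(\sigma).
\end{equation}
For $\varsigma\geq\sigma_0-1$, we simply use that $\|\cL_\infty d\|_{0,\varsigma}\leq C\leq C\,e^{\varsigma/2}$.

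As $d$ is bounded, it is recovered from $\cL_\infty d$ by integrating the first component from $-\infty$ and the second from $+\infty$. Both kernels decay exponentially with rate $2$. In conjunction with the Schauder estimates, this gives
$$
\sup_{\varsigma\in\R}e^{-|\varsigma-\sigma|}\,\|d\|_{2,\varsigma}\leq C\,\sup_{\varsigma\in\R}e^{-|\varsigma-\sigma|}\,\|\cL_\infty d\|_{0,\varsigma}.
$$
We insert \eqref{Ld} and \eqref{beta difference} and absorb the term that contains $d$. It follows that
$$
\|d\|_{2,\sigma}\leq C\sqrt\eps\,N(\sigma)+C\,e^{\sigma/2}.
$$
Next, we compare the means of the second components of \eqref{limit equation} and \eqref{stationary} at $\sigma$. Using that $\lambda=1+e^{2\sigma}$, we obtain
\begin{equation}\label{almost ODE}
|\beta'(\sigma)-\Phi(\tilde\beta(\sigma))|\leq C\sqrt\eps\,N(\sigma)+C\,e^{\sigma/2}.
\end{equation}
By \eqref{Phi} and \eqref{almost ODE}, $|\beta'|\leq C\,P+C\sqrt\eps\,N$ on $(-\infty,\sigma_0]$. By \eqref{slow}, $N\leq C\,P+C\sqrt\eps\,N$, and hence $N\leq C\,P$. The assertion follows from this, \eqref{almost ODE}, and \eqref{Phi}.
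\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Schwarzschild}]
Let $(w,\beta)$ be as in Lemma \ref{lem truncated}. We claim that $\beta(\sigma)\leq\beta_+$ for all $\sigma\leq\sigma_0$. We may assume that $c_+>0$. Let
$$
\beta_1=1+\frac12\log\max\Big\{1,\frac{c_-}{c_+}\Big\}.
$$
If $\eps$ is small, then $\beta(\sigma_0)<\beta_1<\beta_+$. Wherever $\beta\geq\beta_1$, we have $\tilde\beta\geq\beta_1$ and thus $c_-\,e^{-\tilde\beta}\leq e^{-2}\,c_+\,e^{\tilde\beta}$. By Lemma \ref{lem drift},
$$
\beta'\geq-C\,e^{\sigma/2}\qquad\text{wherever }\beta\geq\beta_1\text{ and }\sigma\leq\sigma_0.
$$
Suppose that $\beta(\sigma)>\beta_1$ and let $\varsigma\in(\sigma,\sigma_0)$ be least with $\beta(\varsigma)=\beta_1$. Integration over $[\sigma,\varsigma]$ gives $\beta(\sigma)\leq\beta_1+C$. Since $C$ does not depend on $\eps$, the claim follows from \eqref{beta pm}. The same argument shows that $\beta\geq-\beta_-$ on $(-\infty,\sigma_0]$.

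We conclude that $\tilde\beta=\beta$, so that $(w,\beta)$ solves \eqref{system}. The parameter $s=2\log(1+e^{2\sigma})$ ranges over $(0,\infty)$. By \eqref{Kruskal graph}, $\|Z\|_{C^2}=O(e^{5\sigma/6})$ as $\sigma\to-\infty$. Thus, $\Sigma_s\to\Sigma_0$ in $C^2$ as $s\searrow0$. The remaining assertions follow from Lemma \ref{lem flow}.
\end{proof}

\section{Proof of Theorem \ref{thm local}}

We use normal exponential coordinates about $\Sigma$ with respect to an orthonormal frame whose first vector is $-\vec H/|\vec H|$. By \eqref{symbol},
$$
\cV(j^2Z)=\cV_0+\mathcal PZ+\mathcal QZ+\mathcal N(j^2Z),\qquad \mathcal PZ=|\vec H|^{-2}\,(\Delta_\Sigma Z^1,-\Delta_\Sigma Z^2),
$$
where $\cV_0=\cV(0)$, $\mathcal Q$ is a linear operator of first order, and $\mathcal N$ vanishes to second order at $0$.

\begin{proof}[Proof of Theorem \ref{thm local}]
Let $\delta\in(0,1)$. We write $\|\cdot\|_0$ and $\|\cdot\|_2$ for the norms of $C^{1/2,1/4}$ and $C^{5/2,5/4}$ on $[0,\delta]\times\Sigma$. Given $f$ with $\|f\|_0<\infty$, let $w$ be the solution of
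$$
\partial_sw-\mathcal Pw=f,\qquad w^1(0,\cdot)=0,\qquad w^2(\delta,\cdot)=0.
$$
These are two well-posed scalar problems. We extend $f$ constantly in $s$ and apply the Schauder estimates on intervals of length one. This gives $\|w\|_2\leq C\,\|f\|_0$ and the same bound for the $3/4$-H\"older seminorm of $\nabla w$ with respect to $s$, where $C$ is independent of $\delta$. Since each component of $w$ vanishes at one end of $[0,\delta]$, it follows that
$$
\|w\|_0+\|\nabla w\|_0\leq C\,\delta^{1/4}\,\|f\|_0.
$$
The map $Z=s\,\cV_0+w$ solves \eqref{graph flow} if and only if
$$
f=s\,\mathcal P\cV_0+\mathcal QZ+\mathcal N(j^2Z).
$$
Note that $\|s\|_0\leq2\,\delta^{3/4}$. On the ball $\{\|f\|_0\leq\delta^{1/2}\}$, the right-hand side has norm $O(\delta^{3/4})$ and Lipschitz constant $O(\delta^{1/4})$. For small $\delta$, there is a fixed point, and $\|Z(s,\cdot)\|_{C^2}=O(\delta^{1/2})$. By Lemma \ref{lem regularity}, $Z$ is smooth for $s\in(0,\delta)$.
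\end{proof}

\section{Proof of Theorem \ref{thm start}}

In this section, we write surfaces as graphs in normal exponential coordinates about $\Sigma_0$.

\begin{proof}[Proof of Theorem \ref{thm start} (i)]
Suppose, for a contradiction, that there is such a flow. Let $p\in\Sigma_0$ be the given point. Near $p$, choose null normals $\ell_\pm$ of $\Sigma_s$ whose inner product with a fixed timelike vector field is $1$. We label them so that $\ell_+$ is parallel to $\vec H$ at $p$ when $s=0$. Let $H_\pm=-g(\vec H,\ell_\pm)$. At the point of $\Sigma_s$ over $p$, we have $H_+\neq0$ for $s>0$ and $H_+\to0$ as $s\searrow0$, while $H_-$ has a nonzero limit. The velocity of the graphs is
$$
\frac{\ell_+}{2\,H_+}+\frac{\ell_-}{2\,H_-}+Y,
$$
where $Y$ is tangential. Since the coordinate fields $\partial_1$ and $\partial_2$ are normal along $\Sigma_0$, we have $|Y|=o(|H_+|^{-1})$ over $p$.

The variation of $H_+$ is linear in the velocity. By the Raychaudhuri equation, the first summand contributes $-F(\ell_+)/(2\,H_+)+O(1)$. The second contributes $O(1)$, since $1/H_-$ is bounded in $C^2$ near $p$. The third contributes $Y(H_+)=o(|H_+|^{-1})$. It follows that, over $p$,
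$$
\lim_{s\searrow0}\partial_s(H_+^2)=-F(\ell_+)(p)<0.
$$
This is impossible because $H_+^2$ is positive and tends to $0$ as $s\searrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm start} (ii)]
Let $Y$ be as in the definition of strict stability. We choose a null frame with $k=1/2$ in which both components of $Y$ and of $JY$ are positive. Inequalities between pairs are understood componentwise. Let
$$
\iota(X)=\frac{X}{\eta_0(X,X)}=\Big(\frac1{X^2},\frac1{X^1}\Big),
$$
where $\eta_0$ is the normal metric of $\Sigma_0$ and superscripts denote components. We first find $X>0$ with $JX=\iota(X)$.

If $JX\geq0$, then $X\geq0$. Otherwise, there is $t>0$ such that $X+t\,Y\geq0$ and one component vanishes at some point. By \eqref{Jacobi} and $F_\pm\geq0$, this component of $J(X+t\,Y)$ is nonpositive there, a contradiction. In particular, $J$ is injective and hence invertible.

Let $f\geq0$ and $X=J^{-1}f$. For large $\Lambda$, the Green's functions of $L+\Lambda$ and $L^*+\Lambda$ have a positive lower bound. Thus,
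$$
X^1\geq c\int_{\Sigma_0}f^1+F_-\,X^2\,\dd\mu\qquad\text{and}\qquad X^2\geq c\int_{\Sigma_0}f^2+F_+\,X^1\,\dd\mu
$$
for some $c>0$. Since $F_\pm\not\equiv0$, we conclude that $X\geq c_0\,\|f\|_{L^1}$ for some $c_0>0$. By duality, $\|X\|_{L^1}\leq C_0\,\|f\|_{L^1}$. It follows that
$$
X\mapsto\frac{J^{-1}\iota(X)}{\|\iota(X)\|_{L^1}}
$$
maps the nonempty convex set $\{X\in C^0:X\geq c_0,\ \|X\|_{L^1}\leq C_0\}$ continuously to itself. On this set, $\iota(X)\leq1/c_0$, and $\|\iota(X)\|_{L^1}$ is bounded below by the Cauchy-Schwarz inequality. The image is therefore bounded in $W^{2,2}$. By Schauder's theorem, there is a fixed point. A positive multiple $X$ of it satisfies $JX=\iota(X)$ and is smooth.

Let $s=e^{2\sigma}/2$ and $Z=e^\sigma\,(X+w)$. Then \eqref{graph flow} reads
$$
\partial_\sigma w+X+w=\iota(JX+Jw)+O_2(e^\sigma).
$$
Since $\iota(JX)=X$, this is
\begin{equation}\label{self similar}
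\partial_\sigma w+w+\mathcal Aw=\mathcal N(\sigma,j^2w),\qquad \mathcal Aw=\big(X^1X^1\,(Jw)^2,\ X^2X^2\,(Jw)^1\big),
\end{equation}
where $\mathcal N$ is the sum of a term $O_2(e^\sigma)$ and a function of $j^2w$ that vanishes to second order at $0$. We use the $L^2$-inner product with weight $(X^i)^{-2}$ on the $i$-th component. The product of $\mathcal Aw$ and $\tilde w$ is then $2\int_{\Sigma_0}\eta_0(Jw,\tilde w)\,\dd\mu$. Thus, the elliptic operator $\mathcal A$ is self-adjoint and has discrete spectrum. Choose $\nu\in(0,1)$ such that $1+\nu+\mathcal A$ is invertible.

Let $\|f\|_{0,\sigma}\leq e^{\nu\sigma}$ for all $\sigma\in\R$, where the norms are now taken over $\Sigma_0$. We solve $\partial_\sigma w+w+\mathcal Aw=f$ by integrating from $-\infty$ on the positive spectral subspace of $1+\nu+\mathcal A$ and from $+\infty$ on the negative one. This gives $\|w(\sigma)\|_{L^2}\leq C\,e^{\nu\sigma}$. By the estimate \eqref{Schauder} and approximation of $f$ by smooth functions with compact support, $\|w\|_{2,\sigma}\leq C\,e^{\nu\sigma}$.

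Finally, we multiply $\mathcal N$ by $\chi(\sigma-\sigma_1)$, with $\chi$ as in the proof of Theorem \ref{thm Minkowski}. On the unit ball of the norm $\sup_\sigma e^{-\nu\sigma}\|w\|_{2,\sigma}$, the size and the Lipschitz constant of the resulting term tend to $0$ as $\sigma_1\to-\infty$. By the contraction principle, \eqref{self similar} has a solution on $(-\infty,\sigma_1)$ that tends to $0$ in $C^2$ as $\sigma\to-\infty$. It is smooth by Lemma \ref{lem regularity}.
\end{proof}

\appendix

\section{Model spacetimes and conventions}\label{app conventions}

Metrics have signature $(-,+,+,+)$ and surfaces are embedded. The mean curvature vector $\vec H=\operatorname{tr}A$ of a round sphere in Minkowski space points inward. The null energy condition states that $\operatorname{Ric}(\ell,\ell)\geq0$ for all null vectors $\ell$. Quantities with a bar refer to the model metric $\bar g$. We write $x=r\,\omega$ with $\omega\in S^2$.

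For $m=0$, we let $\bar g=-\dd t^2+|\dd x|^2$ and $M_0=\{|t|<\theta\,(1+r)\}$. For $m=1/2$, we use the Kruskal form
$$
\bar g=\frac{4\,e^{-r}}{r}\,\dd u\,\dd v+r^2\,g_{S^2},\qquad u\,v=(r-1)\,e^r.
$$
In the exterior $\{u,\,v>0\}$, let $t=\log(u/v)$, so that $\bar g=-(1-1/r)\,\dd t^2+(1-1/r)^{-1}\,\dd r^2+r^2\,g_{S^2}$. The bifurcation sphere is $\{u=v=0\}$. We let
$$
M_{1/2}=\{|u|,\,|v|<1/2\}\cup\{u,\,v>0,\ |t|<\theta\,r\}.
$$
In both cases, fix a smooth Riemannian metric near the closure of $M_m$ that equals $\dd t^2+|\dd x|^2$ where $r\geq2$. Using its norm and its connection $D$, we define
$$
\|g-\bar g\|_{(k)}=\sup_{M_m}\sum_{j=0}^k(1+r)^{\tau+j}\,|D^j(g-\bar g)|.
$$
An \emph{asymptotically flat end of rate $\tau$} is a region $\{r>r_0,\ |t|<\theta\,r\}$ in which the derivatives of order $j\leq10$ of $g+\dd t^2-|\dd x|^2$ are $O(r^{-\tau-j})$. We have not tried to minimize the number of derivatives.

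A family $\{\Sigma_s\}$ with area radii $\rho_s=\sqrt{|\Sigma_s|/4\,\pi}\to\infty$ is \emph{asymptotically round} if, for large $s$, $\Sigma_s$ is a graph $\{t=T_s(\omega),\ r=R_s(\omega)\}$ with
\begin{equation}\label{round}
\|T_s\|_{C^2(S^2)}+\|R_s-\rho_s\|_{C^2(S^2)}=O(\rho_s^{1-\tau}).
\end{equation}

\section{Graphs of codimension two}\label{app graphs}

Let $S$ be a closed Riemannian surface and $g$ a Lorentzian metric on an open subset of $\R^2\times S$. We write $z=(z^1,z^2)$ for the coordinates on $\R^2$. Let $Z:S\to\R^2$ have a spacelike graph with induced metric $\gamma$. We write $j^2Z=(Z,\nabla Z,\nabla^2Z)$. Functions of $j^2Z$ may also depend on the base point.

Let $\partial_i^\perp$ be the normal part of $\partial/\partial z^i$. We define $\eta_{ij}=g(\partial_i^\perp,\partial_j^\perp)$ and $h=(h^1,h^2)$ by $-\vec H=h^i\,\partial_i^\perp$. A family of graphs solves \eqref{flow} if and only if $\eta(h,h)>0$ and
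\begin{equation}\label{graph flow}
\partial_sZ=\cV(j^2Z),\qquad\text{where}\qquad\cV=\frac{h}{\eta(h,h)}.
\end{equation}
Under a change of the coordinates $z$, $\cV$ transforms as a vector. Let $\mathcal F(Z,\nabla Z)$ be the area density of the graph and $E_i=\eta_{ij}\,h^j$. The forms $\dd z^i-\dd Z^i$ are conormal and dual to $\partial_i^\perp$. Together with the first variation formula, this gives
\begin{equation}\label{EL}
\eta^{ij}=g^{-1}(\dd z^i-\dd Z^i,\dd z^j-\dd Z^j),\qquad E_i=\mathcal F^{-1}\,\bigg(\frac{\partial\mathcal F}{\partial Z^i}-\operatorname{div}\frac{\partial\mathcal F}{\partial\nabla Z^i}\bigg).
\end{equation}
In local coordinates on $S$, we have $h=-\gamma^{pq}\,\partial_p\partial_qZ$ up to terms of lower order. The principal part of the linearization of $\cV$ is therefore
\begin{equation}\label{symbol}
\eta(h,h)^{-1}\,\mathsf R\,\gamma^{pq}\,\partial_p\partial_q,
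\end{equation}
where $\mathsf R$ is the reflection that fixes $h$ and reverses its $\eta$-orthogonal complement.

\begin{lem}\label{lem regularity}
Every solution $Z\in C^{5/2,5/4}_{loc}$ of \eqref{graph flow} on an open interval is smooth.
\end{lem}

\begin{proof}
Let $\mathcal D$ be $\partial_s$ minus an operator with principal part \eqref{symbol} and coefficients in $C^{1/2,1/4}$. If we freeze the leading coefficients and diagonalize $\mathsf R$, we obtain a forward and a backward heat operator. Both satisfy the interior Schauder estimates on cylinders that extend in both directions of $s$; see \cite{Krylov}. The usual perturbation and interpolation argument gives
\begin{equation}\label{Schauder}
\|w\|_{C^{5/2,5/4}(\Omega')}\leq C\,\big(\|\mathcal Dw\|_{C^{1/2,1/4}(\Omega)}+\|w\|_{L^2(\Omega)}\big)
\end{equation}
for $\Omega'\Subset\Omega\subset\R\times S$. It also applies, with a uniform constant, to operators whose coefficients are bounded in $C^{1/2,1/4}$ and uniformly close to those of $\mathcal D$.

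The spatial difference quotients of $Z$ solve linear equations of this kind with right-hand sides bounded in $C^{1/2,1/4}$. Thus, $\partial_pZ\in C^{5/2,5/4}_{loc}$. By induction, the same holds for all spatial derivatives. The derivatives with respect to $s$ are obtained from \eqref{graph flow}.
\end{proof}

Now suppose that $\Sigma_0=\{z=0\}$ is extremal. The linearization of $h$ at $Z=0$ is the Jacobi operator $J=-\Delta^\perp-Q$ of the normal bundle, where
$$
g(QX,Y)=\langle g(A,X),g(A,Y)\rangle+\operatorname{tr}_{\Sigma_0}\operatorname{Rm}(X,\,\cdot\,,\,\cdot\,,Y).
$$
It is symmetric with respect to $\int_{\Sigma_0}g(\,\cdot\,,\,\cdot\,)\,\dd\mu$. We call $\Sigma_0$ \emph{strictly stable} if there is a spacelike normal field $Y$ such that $JY$ is spacelike and $g(Y,JY)>0$.

Assume that $\ell_+=\partial_1^\perp$ and $\ell_-=\partial_2^\perp$ are null along $\Sigma_0$ and that $k=g(\ell_+,\ell_-)$ is a positive constant. Let $F_\pm=F(\ell_\pm)$. The two null line bundles are parallel, and $g(Q\ell_\pm,\ell_\pm)=F_\pm$. It follows that
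\begin{equation}\label{Jacobi}
J=\begin{pmatrix}L&-F_-/k\\-F_+/k&L^*\end{pmatrix},
\end{equation}
where $L$ is a scalar operator with principal part $-\Delta_{\Sigma_0}$ and $L^*$ is its formal adjoint.

\section{The Hawking mass at infinity}

\begin{lem}\label{lem mass}
Let $\{\Sigma_s\}$ be asymptotically round in an asymptotically flat end of rate $\tau>1/2$. If the slice $\{t=0\}$ has integrable scalar curvature, then $m_H(\Sigma_s)$ converges to its ADM energy $E$.
\end{lem}

\begin{proof}
Let $\rho=\rho_s$. Let $\sec$ be the sectional curvature of $g$ on the tangent planes of $\Sigma_s$ and $A^\circ$ the traceless part of $A$. By the Gauss equation and the Gauss-Bonnet theorem,
$$
m_H(\Sigma_s)=\frac{\rho}{16\,\pi}\int_{\Sigma_s}2\sec-\,g(A^\circ,A^\circ)\,\dd\mu.
$$
By \eqref{round}, the components of $A^\circ$ are $O(\rho^{-1-\tau})$. Thus, the second term contributes $O(\rho^{1-2\tau})$. The curvature of $g$ is $O(\rho^{-2-\tau})$ and its derivative is $O(\rho^{-3-\tau})$. Up to an error $O(\rho^{1-2\tau})$, we may therefore replace $\Sigma_s$ by $S_\rho=\{t=0,\ r=\rho\}$ in the first term.

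The second fundamental form of $\{t=0\}$ is $O(\rho^{-1-\tau})$. On $S_\rho$, this gives $\sec=-G(\nu,\nu)+O(\rho^{-2-2\tau})$, where $G$ is the Einstein tensor of the slice and $\nu$ is the unit normal of $S_\rho$ in the slice. The assertion follows from the formula
$$
E=-\lim_{\rho\to\infty}\frac{\rho}{8\,\pi}\int_{S_\rho}G(\nu,\nu)\,\dd\mu,
$$
which holds under our assumptions; see \cite{MT}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} H.~Bray and P.~Chru\'sciel, The Penrose inequality, in \textit{The Einstein equations and the large scale behavior of gravitational fields}, Birkh\"auser, 2004, 39--70.

\bibitem{BHMS} H.~Bray, S.~Hayward, M.~Mars, and W.~Simon, Generalized inverse mean curvature flows in spacetime, \textit{Comm. Math. Phys.} 272 (2007), 119--138.

\bibitem{BJ} H.~Bray and J.~Jauregui, Time flat surfaces and the monotonicity of the spacetime Hawking mass, \textit{Comm. Math. Phys.} 335 (2015), 285--307.

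\bibitem{Dong} C.~Dong, The $\sigma$-inverse mean curvature flow and the generalized Penrose conjecture, arXiv:2605.26504.

\bibitem{EK} M.~Eichmair and T.~Koerber, Foliations of asymptotically flat manifolds by stable constant mean curvature spheres, arXiv:2201.12081.

\bibitem{Frauendiener} J.~Frauendiener, On the Penrose inequality, \textit{Phys. Rev. Lett.} 87 (2001), 101101.

\bibitem{Hirsch} S.~Hirsch, Hawking mass monotonicity for initial data sets, arXiv:2210.12237.

\bibitem{HI} G.~Huisken and T.~Ilmanen, The inverse mean curvature flow and the Riemannian Penrose inequality, \textit{J. Differential Geom.} 59 (2001), 353--437.

\bibitem{HW} G.~Huisken and M.~Wolff, On the evolution of hypersurfaces along their inverse spacetime mean curvature, arXiv:2208.05709.

\bibitem{Krylov} N.~Krylov, \textit{Lectures on elliptic and parabolic equations in H\"older spaces}, Graduate Studies in Mathematics 12, American Mathematical Society, 1996.

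\bibitem{Mars} M.~Mars, Present status of the Penrose inequality, \textit{Classical Quantum Gravity} 26 (2009), 193001.

\bibitem{MT} P.~Miao and L.-F.~Tam, Evaluation of the ADM mass and center of mass via the Ricci tensor, \textit{Proc. Amer. Math. Soc.} 144 (2016), 753--761.

\bibitem{OpenAI} OpenAI, The spacetime Penrose inequality and enclosing area, preprint (2026), \url{github.com/openai/math}.

\bibitem{PSS} D.~Peterhof, B.~Sandstede, and A.~Scheel, Exponential dichotomies for solitary-wave solutions of semilinear elliptic equations on infinite cylinders, \textit{J. Differential Equations} 140 (1997), 266--308.

\bibitem{Xu} H.~Xu, \textit{Uniformly area expanding flows in spacetimes}, Ph.D. thesis, Duke University, 2014.

\end{thebibliography}

\end{document}
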